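\documentclass{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\partial}
\newcommand{\defin}[1]{\textbf{#1}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{On the homology types of closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed symplectic manifold is almost complex, and it has a class of
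degree two with non-zero top power. We show that every closed
manifold~$X$ with these two properties becomes, after multiplication by
$S^2\times T^2$, homology equivalent to a closed symplectic manifold with
the same fundamental group. There is no condition on $\pi_1(X)$, and the
equivalence holds over its integral group ring. The method also gives,
in every even dimension from six on, Liouville fillings of links of
hypersurface singularities that have less homology than the Milnor fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston \cite{Th} conjectured that a closed almost complex
$2n$-manifold is symplectic as soon as it has a class $a$ of degree two
with $a^n\ne0$. This is false in dimension~$4$ by the work of Taubes
\cite{Ta}. In higher dimensions it remains open, see
\cite[Conjecture~6.1]{El}, and so does the weaker question of whether
such a manifold has at least the homology of a symplectic one, compare
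\cite{LO,TO}. We answer the stable form of this question, in which
one is allowed to multiply by a fixed symplectic manifold.

The closest earlier results control only a part of the topology, or
allow singularities. Gompf \cite{Go} realized every finitely presented
group as the fundamental group of a closed symplectic manifold. Fine
and Panov \cite{FP} showed that every closed oriented manifold of even
dimension receives a map of positive degree from a symplectic one.
Eliashberg and Murphy \cite{EM} constructed symplectic forms with one
conical singularity on connected sums of almost complex with symplectic
manifolds. The link of their singularity is overtwisted, so that it
cannot be removed locally.

\begin{maintheorem}\label{thm:A}
Let $X$ be a closed connected stably almost complex manifold of dimension
$2n\ge6$ with fundamental group~$G$. Let $a\in H^2(X;\ZZ)$ be a class with
$a^n>0$ that takes the value~$1$ on some map $S^2\to X$. Then there are a
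closed symplectic manifold $(X',\omega)$, a symplectomorphism~$\Phi$ of
$X'$ with mapping torus $X'_\Phi$, and a map
$f\colon X'_\Phi\to X\times S^1$ such that
\begin{itemize}
\item[(a)] $f$ induces an isomorphism of fundamental groups;
\item[(b)] $f$ induces an isomorphism on homology with coefficients in
$\ZZ G$;
\item[(c)] the closed $2$-form defined by $\omega$ on $X'_\Phi$
represents $f^*a$.
\end{itemize}
\end{maintheorem}

By (b), the map $f$ is an isomorphism on homology and cohomology for
every local system that comes from~$X$. In particular it identifies the
integral cohomology rings, together with all cohomology operations.

\begin{corollary}\label{cor:main}
Let $X$ be a closed connected stably almost complex $2n$-manifold with
fundamental group~$G$. The following statements are equivalent.
\begin{itemize}
\item[(a)] There is a class $a\in H^2(X;\RR)$ with $a^n\ne0$.
\item[(b)] There is a map from a closed symplectic manifold to
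$X\times S^2\times T^2$ that induces isomorphisms on fundamental groups
and on homology with coefficients in $\ZZ G$.
\end{itemize}
If $X$ is simply connected and $n\ge3$, the factor $S^2$ can be omitted.
\end{corollary}

\begin{example}
All closed oriented $4$-manifolds are stably almost complex. The corollary
therefore applies to each of them with $b_2>0$, including those that
are hyperbolic and those with a definite intersection form.
\end{example}

We do not prove Thurston's conjecture itself, not even after
stabilization. The map~$f$ is in general not a homotopy equivalence, and
it does not preserve characteristic classes.

\begin{question}
In the situation of Theorem~\ref{thm:A}, does $X\times T^2$ carry a
symplectic form?
\end{question}

The proof is an induction on the dimension. We fill the circle bundle
over a symplectic divisor by a manifold that is Weinstein except for some
negative Lefschetz singularities (Section~\ref{sec:model}). We then
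replace the normal disks of the divisor by Seifert surfaces of a torus
knot (Section~\ref{sec:cap}), and we use their genus to cancel the
singularities (Sections~\ref{sec:cancel} and~\ref{sec:bordism}). This
leaves unwanted homology in the middle degree. In
Section~\ref{sec:monodromy} we find a symplectomorphism $\Phi$ such that
$\Phi_*-1$ is invertible on it, so that it disappears in the mapping
torus.

Several of the ideas have precursors. The last step is modeled on the
knot surgery of Fintushel and Stern \cite{FS}. Trading Dehn twists for
commutators by adding genus to a base is familiar from surface bundles
\cite{EKKOS}. Passing a Legendrian through a Weinstein cobordism with
overtwisted negative end by general position is the method of Lazarev
\cite{La} and of Conway and Etnyre \cite{CEt}.

Each cancellation lowers the middle Betti number. This has the following
consequence, which we prove in Section~\ref{sec:links}. Contact manifolds
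of high dimension with many fillings were constructed in \cite{Ob,La};
here the contact manifold is the link of a hypersurface singularity.

\begin{maintheorem}\label{thm:B}
For every $n\ge3$ there are infinitely many $q$ such that the link of
\[
 x^{q+1}+z_1^{q(q+1)}+\dots+z_n^{q(q+1)}=0
\]
has an $(n-1)$-connected Liouville filling whose $n$-th Betti number is
strictly smaller than the Milnor number.
\end{maintheorem}

The results that we need on Weinstein cobordisms and on Donaldson
hypersurfaces are stated in the appendix. For surgery theory we refer to
\cite[Chapters~1, 2 and~5]{Wa}.

\section{A model for negative Lefschetz singularities}\label{sec:model}

Fix $m\ge2$ and a closed ball $\BB$ centered at the origin of
$(\CC^m,\omega_0)$. Let $\beta_0$ be a cut-off function that is $1$ near
the origin and $0$ near $\p\BB$. For $c$ in a small polydisk
$\cP\subset\CC^3$, set
\[
 F_c=\bigl\{z\in\BB\bigm| z_1^4+z_2^2+\dots+z_m^2
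 +\beta_0(z)\,(c_2z_1^2+c_1z_1+c_0)=0\bigr\}.
\]
Let $\Delta\subset\cP$ be the discriminant. The complement
$\cP\setminus\Delta$ is a classifying space for the braid group with
generators $\sigma_1,\sigma_2,\sigma_3$. Fix $c_*\notin\Delta$. Then
$F=F_{c_*}$ is the $A_3$ Milnor fiber, and the $\sigma_i$ act on it as
Dehn twists \cite{KS}. As $F$ is a plumbing of three copies of
$T^*S^{m-1}$, we can choose (enlarging $\BB$ if necessary) a
primitive~$\lambda$ of $\omega_0$ that is standard near $\p\BB$, and such
that the skeleton $\Lambda$ of $(F,\lambda)$ is a chain of three
transverse Lagrangian spheres to which $\lambda$ restricts as zero.

Let $Q$ be a compact oriented surface. A map $u\colon Q\to\cP$ is
\defin{generic} if it meets $\Delta$ only in interior points of $Q$, and
there transversely in the smooth stratum. We call these points
\defin{critical}, and we say that $u$ is \defin{positive} if all of them
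are positive intersections. For generic $u$, the set
\[
 Z(u)=\{(b,z)\in Q\times\BB\mid z\in F_{u(b)}\}
\]
is the total space of an achiral Lefschetz fibration over $Q$. It is cut
out by one complex equation, so that
$TZ(u)\oplus\CC\cong TQ\oplus\CC^m$ defines a stable complex structure.

\begin{lemma}\label{lem:area}
If $u$ is positive, then $\sigma+\omega_0$ is symplectic on $Z(u)$ for
every sufficiently large area form $\sigma$ on $Q$, and it induces the
stable complex structure above. The bound on $\sigma$ is uniform in
compact families.
\end{lemma}

\begin{proof}
Let $g$ be the defining equation. Near a singular point of a fiber, the
derivative of $g$ in the direction of $Q$ is an orientation preserving
isomorphism. Hence $Z(u)$ is there a graph over $\CC^m$, on which
$\sigma$ is a non-negative multiple of
$i\,\p_zg\wedge\overline{\p_zg}$. Thus $\sigma+\omega_0$ is symplectic
there for every $\sigma$. On the remaining compact set, $Z(u)\to Q$ is a
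submersion with symplectic fibers, and
$m\,\sigma\wedge\omega_0^{m-1}$ dominates $\omega_0^m$. Finally $dg$
trivializes the symplectic normal bundle of $Z(u)$ with the correct
orientation.
\end{proof}

A \defin{cancelling path} is a path $\gamma$ from a negative to a
positive critical point, avoiding critical points otherwise, along which
the two local monodromies are inverse half twists. The two thimbles over
$\gamma$ then form a sphere $S_\gamma\to Z(u)$ of dimension $m$. If
$\gamma$ is embedded, the boundary of a disk around $\gamma$ is
contractible in $\cP\setminus\Delta$. We write $u^\gamma$ for a map
obtained by replacing $u$ on this disk by a map into
$\cP\setminus\Delta$.

\begin{lemma}\label{lem:exchange}
Let $\gamma$ and $\gamma'$ be embedded cancelling paths that meet only in
their common initial point, which they leave in different directions.
\begin{itemize}
\item[(a)] $Z(u^\gamma)$ is obtained from $Z(u)$ by surgery on
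$S_\gamma$, and the trace of this surgery is cut out by one complex
equation in $[0,1]\times Q\times\BB$. The spheres $S_\gamma$ and
$S_{\gamma'}$ meet transversely in one point.
\item[(b)] The maps $u^\gamma$ and $u^{\gamma'}$ are homotopic through
generic maps, by a homotopy supported in a disk around
$\gamma\cup\gamma'$.
\end{itemize}
\end{lemma}

\begin{proof}
A half twist determines up to isotopy the arc along which two roots
collide, and $\pi_2(\cP\setminus\Delta)=0$. A generic map of a disk is
therefore determined, up to homotopy through generic maps, by its
boundary values and by its local monodromies along a distinguished
system of paths. This proves~(b), because both maps have a single
critical point in the disk.

For (a), the same remark allows us to assume that $u$ maps a
neighborhood of $\gamma$ into a normal disk of $\Delta$ by
$(b_1,b_2)\mapsto b_1+i(b_2^2-t)$, with $t>0$. Let $t$ decrease through
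zero. In suitable coordinates on the total space of this family we have
$t=b_2^2-\operatorname{Im}\sum z_j^2$. This function has one
non-degenerate critical point, and its ascending sphere is $S_\gamma$.
Thimbles in different directions meet transversely in their center.
\end{proof}

From now on, $Q$ is a disk. For $d\in\{1,5\}$ let $u_d\colon Q\to\cP$ be
a generic map whose critical points spell the word
\[
 \sigma_3^{-1}(\sigma_1\sigma_2)^d,
\]
and that equals $c_*$ near an arc $I\subset\p Q$. We call $Z_d=Z(u_d)$ a
\defin{block}. Blocks have the following properties.

\begin{enumerate}
\item Let $\lambda_Q$ be a sufficiently large Liouville form on $Q$, equal
to $\rho\,d\theta$ near $I=\{\rho=1,\ |\theta|\le1\}$. Then
$\lambda+\lambda_Q$ is a Liouville form near $\p Z_d$. The boundary is
convex, and it contains $(F\times[-1,1],\lambda+d\theta)$; we round the
corners in a small additional collar of the fibers. Its open book is a
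negative stabilization, so it is overtwisted. (This is classical for
$m=2$, and it is \cite[Theorem~1.1]{CMP} otherwise.)
\item The handles of the first three critical points cancel the three
spheres of $F$. Hence $Z_1$ is a ball, and $Z_5$ is diffeomorphic to the
$E_8$ Milnor fiber. The latter has eight $m$-handles, and its
intersection form is unimodular for both parities of $m$.
\item The loops around the first three critical points generate the braid
group, in which all half twists are conjugate. We can therefore join the
negative point to each positive point by a cancelling path composed of the
two distinguished paths and of such loops. For $Z_1$ we fix such paths to
the two positive points, and for $Z_5$ to the last eight. The eight
spheres over them form a basis of $H_m(Z_5)$, since each is one of the
last eight thimbles plus a combination of the first three.
\end{enumerate}
The paths in (3) are only immersed.

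\begin{lemma}\label{lem:count}
Let $M$ be a closed stably complex $2m$-manifold that contains $\nu$
blocks, and a compact domain $A$ on which the stable structure comes from
an almost complex structure. Assume that these subsets are disjoint,
that their complement $E$ is connected, and that
\[
 (-1)^m\bigl(\chi(M)-c_m[M]\bigr)=2\nu .
\]
Then the almost complex structure along $\p E$ extends to one on $E$ that
induces the given stable structure.
\end{lemma}

\begin{proof}
The homotopy fiber of $SO(2m)/U(m)\to SO/U$ is $(2m-2)$-connected, and its
next homotopy group is $\ZZ$. So there is a single obstruction. It is
additive, and on a closed manifold it equals $\frac12(\chi-c_m)$, see
\cite{Su}. Creating a cancelling pair of critical points is a stably
complex bordism by Lemma~\ref{lem:exchange}, and it changes $\chi$ by
$2(-1)^m$. Hence each negative critical point contributes $(-1)^m$, and
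the obstruction on $E$ vanishes.
\end{proof}

\section{The cap associated to a torus knot}\label{sec:cap}

Let $(D,\omega_D)$ be a closed connected symplectic manifold of dimension
$2m-2$, and let $L$ be a line bundle with $c_1(L)=[\omega_D]$. Let
$(Y,\alpha)$ be the corresponding Boothby--Wang bundle, with Reeb flow
$R_t$, $t\in\RR/\ZZ$. We identify $L^i$ with the quotient of
$Y\times\CC$ by the action $(R_t,e^{2\pi\sqrt{-1}\,it})$, so that its
sections are equivariant functions on $Y$. The disk bundle $N_0$ of $L$ is
a symplectic cap of $Y$. We will construct another cap, adapted to a
given contact embedding
\[
 j\colon \bigl(F\times[-1,1],\ker(\lambda+d\theta)\bigr)\to Y .
\]
In this section $F$ and $\Lambda$ may stand for finitely many disjoint
copies. We identify them with their images at $\theta=0$, and we write
$\varphi_t$ for the Liouville flow of $F$.

\begin{lemma}\label{lem:normal}
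After a contact isotopy of $Y$, the projection of $\Lambda$ to $D$ has
only transverse double points, all Reeb chords of $\Lambda$ have rational
length, and $j^*\alpha=\kappa\,(\lambda+d\theta)$ for a constant
$\kappa>0$.
\end{lemma}

\begin{proof}
The first property is generic. The length of each chord can then be
adjusted by an isotopy that agrees with the Reeb flow near one of its
end points.

Write $j^*\alpha=e^h(\lambda+d\theta)$, and let $X_t$ be the Reeb field of
$\alpha_t=e^{th}(\lambda+d\theta)$. Near each point of $\Lambda$ there is a
function that vanishes on $\Lambda$ and whose differential at this point
is $\alpha_0$; where two spheres meet, take $\theta$. A partition of unity
gives a function that vanishes on $\Lambda$ and increases there along all
the $X_t$. Near $\Lambda$, solve $dH_t(X_t)=-h$ with $H_t=0$ on the zero
set of this function. The contact vector field of $H_t$ with respect to
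$\alpha_t$ is tangent to each sphere of $\Lambda$. Its flow thus exists
near $\Lambda$, and it pulls $\alpha_t$ back to $\alpha_0$. It remains to
precompose with the contraction
$(w,\theta)\mapsto(\varphi_{\log\kappa}(w),\kappa\theta)$ for small
$\kappa$, and to extend the resulting isotopy of embeddings to $Y$.
\end{proof}

Because $j$ is an embedding, the length of a chord between two distinct
points of $\Lambda$ now has distance more than $2\kappa$ from $\ZZ$. The
next lemma adapts the argument of Auroux, Gayet and Mohsen \cite{AGM} to
double points.

\begin{lemma}\label{lem:section}
Let $k$ be a sufficiently large multiple of the denominators of the chord
lengths. Then $L^k$ has a section $s$ that satisfies (i) and (ii) of
Theorem~\ref{thm:Donaldson}, with $s=1$ on $\Lambda$ and $|s|=1$ near
$\Lambda$.
\end{lemma}

\begin{proof}
At each double point choose a Darboux chart in which the branches are
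$\RR^{m-1}$ and $i\RR^{m-1}$, and choose a compatible almost complex
structure that is standard in these charts. Each immersed sphere has an
immersed cotangent neighborhood whose fibers are orthogonal to the sphere,
and which is the linear one in the charts. Over it we have
$\alpha=dt-\eta\,d\xi$, where $\eta$ is the fiber coordinate and the
Legendrian sphere is $\{t=0,\eta=0\}$. Consider the section
\[
 \exp\bigl(2\pi ik\,t-\pi k\,|\eta|^2\bigr),
\]
cut off at a small fixed value of $|\eta|$. It is asymptotically
holomorphic, because $\eta\,d\xi+\frac i2\,d|\eta|^2$ is of type $(1,0)$
up to $O(|\eta|^2)$. Let $s_k$ be the sum of these sections over all
spheres and all sheets.

Near a double point, each branch is a cotangent fiber for the other one.
The coordinate $t$ is constant on it, with value in $\frac1k\ZZ$. Thus
$s_k$ is real and at least $1$ on $\Lambda$. By
Theorem~\ref{thm:Donaldson}, there is a section satisfying (i) and (ii)
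at distance less than $1/2$ from $s_k$. Near the projection of $\Lambda$
we deform it to $s_k/|s_k|$ without creating zeros.
\end{proof}

Let $q$ be a large multiple of the denominators, put $p=q+1$ and $k=pq$,
and choose $s$ as in the lemma. The circle acts on points
$v=(x,y)\in\CC^2$ with weights $(q,p)$ and with moment map
$H=\pi(q|x|^2+p|y|^2)$. If $\lambda_0$ is the radial Liouville form of
$\CC^2$, then
\[
 \Omega=d\bigl((1-\epsilon H)\,\alpha+\epsilon\lambda_0\bigr)
\]
descends to $(Y\times\CC^2)/S^1=L^q\oplus L^p$. In the splitting given by
the connection, it equals $(1-\epsilon H)\,\omega_D\oplus\epsilon\omega_0$.

Choose a cut-off function $\beta_1(H)$ that is $1$ for $H\le1/4$ and is
supported in $\{H<1/2\}$. Choose $\beta_2(H)$ equal to $1$ for $H\le1/2$
and to $0$ near $H=1$. For small $\delta>0$, define
\begin{align*}
 N&=\bigl\{[w,v]\bigm| H\le1,\ y^q-x^p=\delta\beta_1\,s(w)\bigr\},&
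 \phi[w,v]&=[w,\psi(v)],\\
 \Sigma&=\bigl\{v\bigm| H\le1,\ y^q-x^p=\delta\beta_1\bigr\},&
 \psi(v)&=(\beta_2/k)\cdot v .
\end{align*}
The surface $\Sigma$ is the fiber of the $(p,q)$ torus knot, and $\psi$ is
its monodromy.

The arc $\ell_0=\Sigma\cap\RR_{\ge0}^2$ joins $(0,\delta^{1/q})$ to
$\p\Sigma$. We call its rotations $\ell_i=(i/k)\cdot\ell_0$ \defin{rays}.
Two different rays $\ell_i$ and $\ell_{i'}$ are disjoint unless
$i\equiv i'\bmod q$, and then they share only their inner end point.
Let $\Gamma\subset\Sigma$ be the union of the sector
\[
 \{t\cdot v\mid v\in\ell_0,\ H(v)\ge1/2,\ |t|\le\kappa\}
\]
with a thin neighborhood of those rays $\ell_i$ for which $|i|<\kappa k$
and the residue of $i$ modulo $q$ lies in $[0,\kappa q]$.

\begin{proposition}\label{prop:cap}
If $\delta$ and then $\epsilon$ are chosen small enough, $(N,\Omega)$ is a
compact symplectic manifold with concave boundary
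$(Y,(1-\epsilon)\alpha)$. The map $\phi$ is a symplectomorphism of $N$
that is the identity near $\p N$. Moreover:
\begin{itemize}
\item[(a)] The projection $N\to D$ is $m$-connected, and $\phi_*-1$ is
invertible on its relative homology $H_*(D,N)$, for every local system on
$D$.
\item[(b)] For some neighborhood $F_0\subset F$ of $\Lambda$, there is a
symplectic embedding into $N$ of $F_0\times\Gamma$ with the form
$(1-\epsilon)\kappa\,d\lambda+\epsilon\omega_0$. It identifies $\phi$
with $\mathrm{id}\times\psi$ over $\Gamma\cap\psi^{-1}(\Gamma)$. Near
$\p N$, it agrees up to scale with the splitting
\begin{equation}\label{eq:splitting}
 (w,\rho,\theta)\mapsto\bigl(\rho,\,j(\varphi_{-\log\rho}(w),\theta)\bigr)
\end{equation}
of the symplectization, which pulls $\rho\alpha$ back to
$\kappa(\lambda+\rho\,d\theta)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $C=s^{-1}(0)$. By (i), there is an almost complex structure on $D$,
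tamed by $\omega_D$, for which $\nabla s$ is complex linear near $C$. Its
lift to $L^q\oplus L^p$ is tamed by $\Omega$, and $N$ is an almost complex
submanifold near $C\times\{0\}$. On the remaining compact part, $N\to D$ is
a submersion with symplectic fibers, so that
$\Omega^m=m\epsilon\,\omega_D^{m-1}\wedge\omega_0+O(\epsilon^2)$ is
positive. Near its boundary, $N$ is the product of $Y$ with a piece of
$\ell_0$, and there $\Omega=d((1-\epsilon H)\alpha)$. The map $\phi$ is
generated on $L^q\oplus L^p$ by a function of $H$, and it preserves $N$.

(a) Let $D_0$ be the complement of a small tubular neighborhood of $C$.
The part of $N$ over a normal disk of $C$ retracts to a Milnor tube of
$y^q-x^p$, which is contractible. Over $D_0$, the projection is a bundle
with fiber $\Sigma$. By (ii), $D$ is obtained from the tubular
neighborhood by attaching cells of dimension at least $m-1$. As $\Sigma$ is
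connected, the mapping cylinder is obtained from $N$, up to homotopy, by
attaching cells of dimension at least $m+1$. Furthermore
\[
 H_*(D,N;\mathcal A)\cong
 H_{*-2}\bigl(D_0,\p D_0;\,\mathcal A\otimes H_1(\Sigma)\bigr),
\]
where $H_1(\Sigma)$ is regarded as a local system, and $\phi$ acts through
$\psi_*$ on the coefficients. The determinant of $\psi_*-1$ is the value
at $1$ of the Alexander polynomial of a knot, so it is $\pm1$.

(b) On $F$ we can write $s=e^{-2\pi ikg}$ near $\Lambda$, with $g=0$ on
$\Lambda$. Then $\iota(w,v)=[R_{\beta_2g(w)}(w),v]$ takes values in $N$
and intertwines $\mathrm{id}\times\psi$ with $\phi$. We have
\[
 \iota^*\Omega=d\vartheta+\epsilon\omega_0,\qquad
 \vartheta=(1-\epsilon H)\bigl(\kappa\lambda+d(\beta_2g)\bigr).
\]
The form $\vartheta$ is pulled back from the product of $F$ with the
interval of values of $H$. On this product $d\vartheta$ is symplectic on
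every slice. Its kernel is tangent to the product of each sphere of
$\Lambda$ with the interval, since $\vartheta$ vanishes on this
$m$-dimensional submanifold. Following the kernel from $H=1$ thus turns
$d\vartheta$ into $(1-\epsilon)\kappa\,d\lambda$ near $\Lambda$. This
change of coordinates commutes with $\psi$, and where $\beta_2=0$ it is
the Liouville rescaling in \eqref{eq:splitting}.

It remains to see that $\iota$ is injective on $\Lambda\times\Gamma$, that
is, that $t\cdot\Gamma$ is disjoint from $\Gamma$ whenever $t$ is the
length of a chord between distinct points. The two ranges of angles are
disjoint, because $t$ has distance more than $2\kappa$ from $\ZZ$. The
inner end points of the rays are different as well, because the residues
modulo $q$ are shifted by $tk\equiv tq$.
\end{proof}

\section{Cancelling the negative critical points}\label{sec:cancel}

Let $X$ be a manifold with a line bundle $L$, and put $a=c_1(L)$. We use
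the letter $L$ also for all pull-backs. In this section we are given the
following data.
\begin{itemize}
\item A closed $2m$-manifold $M=W\cup_YN_0$, with $D$, $Y$ and $N_0$ as
above.
\item A decomposition of $W$ into finitely many blocks, a possibly empty
Weinstein domain $V$, and a Weinstein cobordism $E$ from the boundaries of
these pieces to $(Y,\ker\alpha)$.
\item A map $f\colon M\to X$ that is constant on the blocks and factors
through $D$ on $N_0$, such that the tautological section of $L$ over
$N_0$ extends to a section of unit length over $W$.
\end{itemize}

The stable manifolds of $E$ meet its negative boundary in submanifolds of
dimension at most $m-1$. After a small contact isotopy of the gluing map,
they miss the copy of $\Lambda$ in the boundary of each block. After a
further contraction as in Lemma~\ref{lem:normal}, they miss all of
$F\times[-1,1]$. The Liouville flow then carries these subsets to a
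contact embedding $j$ into $Y$. We normalize $j$, construct the cap $N$,
and set
\[
 M^*=W\cup_YN .
\]
To glue the forms, multiply $\Omega$ by $T/((1-\epsilon)\kappa)$ for a
large $T$, and cut the completion of $W$ off at the corresponding level.
By \eqref{eq:splitting}, every block is joined to $\p N$ by the symplectic
product of $F$ with the strip $[1,T]\times[-1,1]$. For large $T$ we have
$\varphi_{-\log T}(F)\subset F_0$, so that Proposition~\ref{prop:cap}.(b)
continues this product over $\Gamma$. Every block is thus enlarged to a
copy of $Z(u)\subset M^*$, where $u$ is the extension of $u_d$ by the
constant $c_*$ to the surface
\[
 \widehat Q=Q\cup\bigl([1,T]\times[-1,1]\bigr)\cup\Gamma .
\]
These copies are disjoint from each other and from $V$. If $u'$ is generic
and agrees with $u$ near $\p\widehat Q$, we denote by $M(u')$ the result of
replacing $Z(u)$ by $Z(u')$. When there are several blocks, this is done
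for all of them. We extend $\psi$ by the identity over $Q$ and the strip.

\begin{proposition}\label{prop:cancel}
If $q$ is large enough, the following statements hold.
\begin{itemize}
\item[(a)] There are embedded cancelling paths $\gamma_i$ in $\widehat Q$,
two for $Z_1$ and eight for $Z_5$, that meet only in the negative point.
The path $\psi(\gamma_1)$ lies in $\widehat Q$, and it also meets
$\gamma_2$ only in this point.
\item[(b)] Let $M^*\to M$ be the identity on $W$ and a map over $D$ on
$N$. It sends the classes of the spheres $S_{\gamma_i}$ to those of the
spheres fixed in Section~\ref{sec:model}. The resulting map
$f\colon M^*\to X$ extends $\psi$-invariantly from $Z(u)$ to
$\widehat Q\times\BB$, and hence defines maps $f\colon M(u')\to X$.
\item[(c)] For a compact family of positive maps $u'$, the manifolds
$M(u')$ carry a family of symplectic forms in the class $f^*a$ that
restrict to the given form on $V$. If $u'$ and $u'\circ\psi^{-1}$ both
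belong to the family, then $\phi$ induces a symplectomorphism
$M(u')\to M(u'\circ\psi^{-1})$.
\end{itemize}
\end{proposition}

In (c), we extend $u'$ by $c_*$ over $\Sigma$, and we require
$u'\circ\psi^{-1}$ to equal $c_*$ on $\Sigma\setminus\Gamma$.

\begin{proof}
(a) Put the immersed paths of Section~\ref{sec:model} in general position.
By an ambient isotopy that fixes the critical points, move all their
double points into the strip, beyond a cross-section $\{\rho=\rho_0\}$.
Beyond this cross-section, the paths consist of a number $h$ of arcs that
does not depend on $q$. Number their $2h$ end points in order. If the
$l$-th end point belongs to the $i$-th arc, we assign to it the ray
$\ell_{lq+2i}$. For large $q$, these rays and their successors lie in
$\Gamma$, and they reach the strip in the same order as the end points. Join
the end points to their rays by disjoint segments.

The two rays of the $i$-th arc have a common inner end point, so they form
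a new arc. Different new arcs are disjoint, as their residues differ. The
image $\psi(\ell_r)$ lies in the union of $\ell_{r+1}$ with the part of
the sector between $\ell_r$ and $\ell_{r+1}$. Since we used only even
residues, the image of each new arc misses all the other ones.

(b) Collapse $\Gamma$ to an interval by means of $H$. This turns
$\widehat Q$ into a contractible space $Q^\flat$, and $Z(u)$ into a space
$Z^\flat\subset Q^\flat\times\BB$ that deformation retracts to the block.
In $Q^\flat$, the new paths are homotopic to the old ones in the
complement of the critical points. On $F\times\Gamma$, the projection to
$D$ factors through this collapse, and the first claim follows. For the
same reason $f$ factors through $Z^\flat$. It is null-homotopic there, so
it extends over $Q^\flat\times\BB$.

(c) The area form of $\Gamma$ and the area of the strip grow linearly with
$T$. Reparametrize the union of $Q$ and the strip by a diffeomorphism that
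is the identity near $\Gamma$ and near the part of $\p Q$ on which $u$ is
not constant. This does not affect the germ of the symplectic form along
$\p Z(u)$. By Moser's lemma, if $T$ is large, we can achieve in this way
that the area form is nowhere smaller than $d\lambda_Q$ on $Q$, and that
it is as large as we like on the compact set where the maps $u'$ differ
from $u$. Now Lemma~\ref{lem:area} gives the symplectic forms. The
symplectomorphism is $\psi\times\mathrm{id}$ near the set where $u'$ is
not constant, and $\phi$ elsewhere.

All these forms are restrictions of one closed form on
$M^*\cup(\widehat Q\times\BB)$. On $M^*$ it is the curvature of a
connection on $L$, because the connection form
$(1-\epsilon H)\alpha+\epsilon\lambda_0$ extends over $W$ as a primitive;
here we undo the scaling by $T$. The pair $(\widehat Q\times\BB,Z(u))$ has
no homology in degrees up to $2$, since the thimbles kill the spheres of
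$F$. Hence the class equals $f^*a$ on the whole union.
\end{proof}

\section{Symplectic representatives of bordism classes}\label{sec:bordism}

Let $X$ and $a=c_1(L)$ be as in Theorem~\ref{thm:A}. For a stable complex
bundle $\zeta$ over $X$, let $\Omega_*(\zeta)$ be the bordism group of
closed manifolds $M$ with a map $f\colon M\to X$ and a stable isomorphism
of real bundles $TM\cong f^*\zeta$. Passing to the zero set of a section
of $L$ defines a homomorphism
$\cap L\colon\Omega_{*}(\zeta)\to\Omega_{*-2}(\zeta-L)$.

A \defin{symplectic representative} of a class in $\Omega_{2m}(\zeta)$ is a
connected representative with a symplectic form in the class $f^*a$, such
that $f$ is $m$-connected and the symplectic form induces the stable
complex structure of $f^*\zeta$.

For $p=q+1$ and $k=pq$, consider the fiber preserving map
\[
 (g_1,g_2)\colon L^q\oplus L^p\to L^k\oplus L,\qquad
 (x,y)\mapsto(y^q-x^p,\ y\bar x).
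\]
It is proper, and it has degree one, because $g_2$ maps the cusp
$\{g_1=0\}$ bijectively onto $\CC$ preserving the orientation. Maps of this
kind go back to Meyerhoff and Petrie \cite{MP}. Pull it back to $M$, and
take the zero set of a bounded transverse perturbation. This defines a
homomorphism
\[
 \Psi_q\colon\Omega_*(\zeta)\to\Omega_*(\zeta+L^q+L^p-L^k-L)
\]
that commutes with $\cap L$ and preserves the fundamental class in
$H_*(X)$.

\begin{lemma}\label{lem:Psi}
In the situation of Section~\ref{sec:cancel}, suppose that $M$ represents
a class in $\Omega_{2m}(\zeta)$, and that the structures on $N_0$, $E$ and
the blocks induce its stable complex structure. Suppose also that $f$ is
$m$-connected, that $V$ is empty, and that all blocks are copies of $Z_1$.
Then $M(u^{\gamma_1})$ is a symplectic representative of $\Psi_q[M]$.
\end{lemma}

\begin{proof}
Let $t$ be the extension of the tautological section, and let $c$ be the
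value of $|g_2|$ on $\p\Sigma$. The equations $g_1=\delta\beta_1s$ and
$g_2=ct$ have exactly one solution over each point of $W$, and over $N_0$
they cut out a copy of $N$. So $M^*$ represents $\Psi_q[M]$. Along the
cusp, the differential of $(g_1,g_2)$ is triangular with orientation
preserving real $2\times2$ blocks, and hence canonically homotopic to a
complex linear map. It follows that the stable complex structure is the
given one on $W$, while on $N$ it is the one given by
\[
 TN\oplus L^k\cong TD\oplus L^q\oplus L^p ,
\]
which is that of $\Omega$.

Over $F\times\Gamma$, this isomorphism is homotopic to the sum of one that
depends only on $F$ and a stable trivialization of $T\Gamma$. With respect
to this trivialization, the bundle data on $Z(u)$ descend to the space
$Z^\flat$, which is contractible. They therefore extend over
$\widehat Q\times\BB$. By Lemma~\ref{lem:exchange}.(a), the manifold
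$M(u^{\gamma_1})$ is then bordant to $M^*$, and by Lemma~\ref{lem:area} it
has the correct stable complex structure. Finally $M^*\to X$ is
$m$-connected by Proposition~\ref{prop:cap}.(a). The surgeries preserve
this property, because $S_{\gamma_1}$ has the dual sphere $S_{\gamma_2}$
and both spheres are null-homotopic in $X$.
\end{proof}

Denote by $Y_X$ and $Y_M$ the circle bundles of $L$ over $X$ and over $M$.

\begin{lemma}\label{lem:filling}
Let $m\ge2$ and $\mathbf x\in\Omega_{2m}(\zeta)$, and let $D$ be a
symplectic representative of $\mathbf x\cap L$. Then $\mathbf x$ is
represented by a manifold $M=W\cup_YN_0$ with $L$ trivialized over $W$ as
in Section~\ref{sec:cancel}, such that $W$ is built from $Y$ by handles of
index at least $m$, and such that the maps $W\to Y_X$, $W\to Y_M$ and
$M\to X$ are $m$-connected.
\end{lemma}

\begin{proof}
Take any representative, and remove a neighborhood of the zero set of a
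section of $L$. Attach the circle bundle over a bordism from this zero set
to $D$. This gives a manifold $W\to Y_X$ with boundary $Y$, and
$W\cup N_0$ represents $\mathbf x$. By surgery below the middle dimension
we make $W\to Y_X$ $m$-connected. Since $Y\to Y_X$ is $(m-1)$-connected, so
is the pair $(W,Y)$.

For $m\ge3$ this gives the handle decomposition by Wall's theorem
\cite{Wa2}: an $r$-connected cobordism of dimension at least $r+4$ needs no
handles of index $\le r$. For $m=2$, the core of each $1$-handle can be
closed up to a contractible circle. Surgery on this circle, with the
framing that preserves the bordism class, trades the handle for a
$2$-handle.

The manifold $Y_M$ is the open book with page $W$ and trivial monodromy.
It is obtained from $W$ by attaching cells of dimension at least $m+1$. So
$W\to Y_M$ is $m$-connected, and then the same holds for $Y_M\to Y_X$ and
for $M\to X$.
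\end{proof}

\begin{proposition}\label{prop:induction}
For every $m$ with $1\le m<n$, there are a stable complex bundle $\zeta$
and a class $\mathbf x\in\Omega_{2n}(\zeta)$ with fundamental class $[X]$
such that $\mathbf x\cap L^{n-m}$ has a symplectic representative. Here
$\cap L^{n-m}$ stands for the $(n-m)$-th iterate of $\cap L$.
\end{proposition}

\begin{proof}
For $m=1$, let $\mathbf x$ be the class of the identity, with
$\zeta=TX+r(\bar L-L)$; the underlying real bundle does not depend on $r$.
Represent $\mathbf x\cap L^{n-1}$ by a connected surface whose fundamental
group maps onto $G$. Its first Chern number is even, and it decreases by
$2a^n$ when $r$ increases by one. For large $r$, we can thus add trivial
handles until it equals the Euler characteristic. Then we choose an area
form of total area $a^n$.

Let now $m\ge2$, and apply Lemma~\ref{lem:filling} to
$\mathbf x\cap L^{n-m}$, with $\mathbf x$ given by the previous step. A
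connected sum with $S^m\times S^m$ in $W$ preserves the bordism class and
increases $(-1)^m(\chi-c_m)$ by $2$. We may therefore assume that this even
number equals $2\nu>0$. Regard $\nu$ balls in $W$ as copies of $Z_1$. If
$m\ge3$, then Lemma~\ref{lem:count} and Theorem~\ref{thm:Weinstein} turn
their complement into a Weinstein cobordism to $Y$. By
Lemma~\ref{lem:Psi}, the class $\Psi_q\mathbf x$ has the desired property.

If $m=2$, Theorem~\ref{thm:Weinstein} needs an overtwisted positive end,
and we first modify $W$. Let $Z'$ be the fibration over a disk with the
word $\sigma_3^2\,\sigma_3^{-1}\sigma_1\sigma_2$. It is bordant relative
to its boundary to the fibration with the word
$\sigma_3\sigma_1\sigma_2$, which is the standard ball. So we may replace
$W$ by its boundary connected sum with $Z'$. The first two letters then
define a Weinstein cobordism from the overtwisted manifold $Y\#\,\p Z_1$
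to $Y$, and the complement of this cobordism is diffeomorphic to the old
$W$. We apply the argument above to this complement, including the
cobordism in the set $A$ of Lemma~\ref{lem:count}.
\end{proof}

\section{Construction of the monodromy}\label{sec:monodromy}

We now carry out the last step of the induction with a single block $Z_5$,
and deduce Theorem~\ref{thm:A}. To adjust the number of blocks we use the
following manifold.

\begin{lemma}\label{lem:Theta}
For $n\ge3$ there is a closed $(n-1)$-connected stably complex
$2n$-manifold $\Theta$, whose stable complex tangent bundle is trivial away
from a point, such that $(-1)^nc_n[\Theta]>b_n(\Theta)$.
\end{lemma}

\begin{proof}
For odd $n$ the group $\pi_{2n}(BO)$ is finite, so $S^{2n}$ has stable
complex structures with $c_n$ of either sign. For even $n$, take a closed
almost parallelizable $(n-1)$-connected manifold with non-zero definite
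intersection form, as given by Milnor's plumbing. The connected sum of two
copies has a stable complex structure pulled back from $S^{2n}$. By the
signature theorem,
\[
 b_n=\frac{2^{n+1}(2^{n-1}-1)\,|B_n|}{n!}\;|c_n|
 \le 2\,\zeta(n)\,(2/\pi)^n\,|c_n|<|c_n| ,
\]
where $B_n$ is the Bernoulli number and $\zeta(n)$ is the value of the zeta
function. Choose the orientation for which $c_n>0$.
\end{proof}

Apply Lemma~\ref{lem:filling} with $m=n$ to the class given by
Proposition~\ref{prop:induction} for $m=n-1$. We get an $n$-connected map
$M=W\cup N_0\to X$ of degree one. Since $a$ takes the value $1$ on a
sphere, we have
\[
 \pi_1(W)=\pi_1(Y_X)=G .
\]
From now on, homology has coefficients in $\ZZ G$. For an $n$-connected map
of degree one to $X$, we write $K(\cdot)$ for its kernel on $H_n$. This is
the only non-zero kernel. It is stably free, and its intersection form
$\langle\cdot,\cdot\rangle$ is unimodular.

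We take connected sums inside $W$, extending $f$ by a constant map. First
we add the double $\p(Z_5\times[0,1])$, so that $W$ contains a block $Z_5$
with its stable complex structure. Let $K_Z\subset K(M)$ be the unimodular
summand carried by this block, and let $K_V$ be its orthogonal complement.
Next we add copies of $S^n\times S^n$ until $K_V$ is the orthogonal sum of
a free module and two hyperbolic planes. A copy of $\Theta$ decreases
$(-1)^n(\chi-c_n)$. After adding enough of them, followed by further copies
of $S^n\times S^n$, we thus have
\begin{equation}\label{eq:one}
 (-1)^n\bigl(\chi(M)-c_n[M]\bigr)=2 .
\end{equation}
The stable tangent bundle is still pulled back from $X$ away from a point,
so Wall's self-intersection form $\mu$ is defined on $K(M)$.

\begin{lemma}\label{lem:plumbing}
There is a plumbing $V\subset W\setminus Z_5$ of disk cotangent bundles of
$n$-spheres, whose zero sections form a basis of $K_V$, such that the
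complement $E$ of $V\cup Z_5$ in $W$ carries the structure of a Weinstein
cobordism from $\p V\sqcup\p Z_5$ to $Y$.
\end{lemma}

\begin{proof}
Regard $T^*S^n$ as an affine quadric, with its stable complex
trivialization, and let $\mu_0$ be the value of $\mu$ on the zero section.
Let $(v_1,w_1)$ and $(v_2,w_2)$ be the two hyperbolic pairs in $K_V$, and
let the $y_i$ be a basis of their complement. The elements
\[
 v_1+w_1\mu_0,\quad v_1+w_1\mu_0+w_2,\quad
 v_2+w_2\mu_0,\quad v_2+w_2\mu_0+w_1,\quad
 y_i+v_1+w_1\bigl(\mu_0-\mu(y_i)\bigr)
\]
form a basis $x_1,\dots,x_r$ of $K_V$ with $\mu(x_i)=\mu_0$ for all $i$.
Here we have lifted the values of $\mu$ to $\ZZ G$.

The map $\pi_n(W)\to\pi_n(Y_M)=\pi_n(M)$ is onto, and $\p Z_5$ is a homotopy
sphere. So every $x_i$ is represented by a sphere in $W\setminus Z_5$
together with a null-homotopy in $X$, which trivializes the stable complex
tangent bundle along the sphere. By the Hirsch--Smale theorem, we obtain an
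immersion of the disk cotangent bundle that matches the two stable
trivializations. Its zero section has self-intersection number
$\mu(x_i)-\mu_0=0$, so it can be made embedded by the Whitney trick. Make
the different spheres transverse. A regular neighborhood $V$ of their union
is then a plumbing of these cotangent bundles. Its stable complex structure
agrees with that of $W$ over each sphere, and hence over all of $V$, because
$SO/U$ is simply connected.

By general position, $\pi_1(E)=G$. Duality gives
$H_i(E,Y)\cong H^{2n-i}(W,V\cup Z_5)$. The spaces $W$, $V$ and $Z_5$ have
the homotopy type of $n$-complexes, and the map
$H^n(W)\to H^n(V\cup Z_5)$ is onto because $K(M)$ is unimodular. Hence
$(E,Y)$ is $(n-1)$-connected. By \cite{Wa2}, $E$ is built from its other
boundary by handles of index at most $n$. We conclude with \eqref{eq:one},
Lemma~\ref{lem:count} and Theorem~\ref{thm:Weinstein}.
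\end{proof}

We are now in the situation of Section~\ref{sec:cancel}. Let $K_N$ be the
kernel of $H_n(M^*)\to H_n(M)$. By excision it equals $H_{n+1}(D,N)$, and
it is carried by $N$. This gives an orthogonal decomposition
\[
 K(M^*)=K_0\oplus K_Z,\qquad\text{where } K_0=K_N\oplus K_V .
\]
Let $\tau_1,\dots,\tau_r$ be the Dehn twists along the zero sections in
$V$, and let $A$ be the automorphism of $K(M^*)$ induced by
$\phi\circ\tau_1\cdots\tau_r$. Let $e_i$ be the class of $S_{\gamma_i}$.
All lifts to the universal cover are chosen with the center of the negative
thimbles as base point.

\begin{lemma}\label{lem:A}
The map $A$ is the identity on $K_Z$, it preserves $K_0$, and $A-1$ is
invertible on $K_0$. The classes $e_1,\dots,e_8$ project to a basis of
$K_Z$.
\end{lemma}

\begin{proof}
The sets $N$, $V$ and $Z_5$ are disjoint, so $A$ respects the
decomposition. On $K_N$ we use Proposition~\ref{prop:cap}.(a). On $K_V$ we
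have $\tau_i(v)=v\pm x_i\langle x_i,v\rangle$. The coordinates of $(A-1)v$
are therefore obtained from the numbers $\langle x_i,v\rangle$ by a
triangular matrix with $\pm1$ on the diagonal, and $K_V$ is unimodular. The
last claim follows from Proposition~\ref{prop:cancel}.(b) and from
property~(3) of the blocks.
\end{proof}

If $\gamma$ and $\gamma'$ are as in Lemma~\ref{lem:exchange}, with classes
$e$ and $e'$, then surgery gives $K(M(u^\gamma))=e^\perp/e$. Every class in
this quotient has a unique representative orthogonal to $e'$.

\begin{lemma}\label{lem:transport}
The isomorphism $e^\perp/e\to e'^\perp/e'$ induced by the homotopy in
Lemma~\ref{lem:exchange}.(b) sends $[v]$ to $[v]$ whenever $v$ is orthogonal
to both $e$ and $e'$.
\end{lemma}

\begin{proof}
The homotopy changes only the part $Z_O$ of $Z(u)$ over a disk $O$ around
$\gamma\cup\gamma'$. Up to homotopy, $Z_O$ is obtained from $F$ by
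attaching three cells along the same vanishing cycle. It is simply
connected with free homology, and $e,e'$ is a basis of $H_n(Z_O)$. By
duality, $v$ has trivial image in $H_n(Z_O,\p Z_O)$. So it is represented
by a cycle outside $Z_O$, and this cycle does not move.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $X'=M(u^{\gamma_1})$, and note that $u^{\gamma_1}\circ\psi^{-1}$ is a
choice of $u^{\psi(\gamma_1)}$. Lemma~\ref{lem:exchange}.(b) and
Proposition~\ref{prop:cancel}.(a) give a path of positive maps that runs
through
\[
 u^{\psi(\gamma_1)},\ u^{\gamma_2},\ u^{\gamma_3},\ \dots,\
 u^{\gamma_8},\ u^{\gamma_1}.
\]
By Proposition~\ref{prop:cancel}.(c), it defines a path of symplectic
manifolds with constant cohomology class. The map
$\phi\circ\tau_1\cdots\tau_r$ is a symplectomorphism from $X'$ to the first
of them. Composing it with Moser's isotopy along the path, we obtain a
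symplectomorphism $\Phi$ of $X'$. The map $f$ is defined along the whole
path and is invariant under $\phi$. It is invariant under each $\tau_i$ up to
a homotopy supported in $V$, since the zero sections are null-homotopic in
$X$. We thus get a map $f\colon X'_\Phi\to X\times S^1$ over $S^1$. It is
$n$-connected on the fibers, which proves~(a).

By the Wang sequence, (b) follows once we know that $\Phi_*-1$ is bijective
on $K(X')=e_1^\perp/e_1$. For $v\in K(M^*)$ and $b_1,\dots,b_8\in\ZZ G$,
put
\[
 v_1=Av,\qquad v_i=v_{i-1}+e_ib_i\quad(2\le i\le8).
\]
Lemma~\ref{lem:transport} says that $\Phi_*[v]=[v_8]$, provided that
\begin{equation}\label{eq:perp}
 v\perp e_1,\qquad v_i\perp e_{i+1}\quad(1\le i\le7),\qquad v_8\perp e_1 .
\end{equation}
For any given class $[v]$, these conditions can be met by choosing first the
representative $v$ and then $b_2,\dots,b_8$.

Suppose that $\Phi_*[v]=[v]$. Then $(A-1)v+\sum_{i=1}^8e_ib_i=0$ for some
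$b_1$. By Lemma~\ref{lem:A}, all the $b_i$ vanish and $v$ lies in $K_Z$. Now
\eqref{eq:perp} shows that $v$ is orthogonal to all the $e_i$, so $v=0$.

For surjectivity, let $w\in e_1^\perp$. By Lemma~\ref{lem:A} we can write
$w=(A-1)v+\sum_{i=1}^8e_ib_i$. We are free to add to $v$ an element of
$K_Z$, and this adds the same element to every $v_i$. Its eight pairings
with the $e_i$ can be prescribed arbitrarily. We use this to fulfill the
first eight conditions in \eqref{eq:perp}. The last one then holds as well,
because $v_8=v+w-e_1b_1$. Hence $\Phi_*[v]-[v]=[w]$, and (b) is proved.

Finally, the class of the closed form on $X'_\Phi$ agrees with $f^*a$ on the
fiber. The difference is the product of a class in $H^1(X';\RR)$ with the
generator of $H^1(S^1)$. We remove it by composing $\Phi$ with a symplectic
isotopy of the appropriate flux, and obtain~(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
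Statement (b) implies (a) by the K\"unneth formula. Conversely, we may
assume that $n\ge2$, that $a$ is integral and, after reversing the
orientation if necessary, that $a^n>0$. Apply Theorem~\ref{thm:A} to
$X\times S^2$ and to the sum of $a$ and the generator of $H^2(S^2)$. The
manifold $X'_\Phi\times S^1$ is symplectic, with the sum of $\omega$ and an
area form on $T^2$. If $X$ is simply connected, we can choose $a$ primitive
and apply the theorem to $X$ itself.
\end{proof}

\section{Small fillings of singularity links}\label{sec:links}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\overline\Theta$ be the manifold of Lemma~\ref{lem:Theta} with the
opposite orientation. Take $X=\CP^n$, $D=\CP^{n-1}$ and
$M=\CP^n\#\,\overline\Theta$. Then $W$ is a punctured $\overline\Theta$, and
\[
 (-1)^n\bigl(\chi(M)-c_n[M]\bigr)=b_n(\Theta)+|c_n[\Theta]|=:2\nu .
\]
As in Proposition~\ref{prop:induction}, we decompose $W$ into $\nu$ copies
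of $Z_1$ and a Weinstein cobordism. For infinitely many $q$,
Proposition~\ref{prop:cancel} gives a closed symplectic manifold
$M'=M(u^{\gamma_1})$.

Consider $D'=N\cap\{y=0\}$. It is disjoint from the copies of $Z(u)$,
because $y$ does not vanish on $\Gamma$. It is symplectic by the argument
used for $N$ in Proposition~\ref{prop:cap}. The section $y$ of $L^p$
extends without zeros over $W$, and the surgeries do not change $H_2$, so
$D'$ is dual to $p$ times the symplectic class of $M'$. The complement $U$
of a tubular neighborhood of $D'$ is therefore a Liouville domain, and its
boundary is the Boothby--Wang bundle of $L^p$ over $D'$, see \cite{Gi}.

By the last part of Theorem~\ref{thm:Donaldson}, and because the smooth
hypersurfaces of degree $k$ form a connected family, $s$ can be deformed
through sections satisfying (i) to $s_0=z_1^k+\dots+z_n^k$. By Moser's
theorem, $D'$ is then symplectomorphic to the K\"ahler manifold
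$\{x^p+s_0=0\}\subset L^q$. So $\p U$ is the quotient by $\ZZ_p$ of the link
in the statement.

The same deformation shows that the union of $N$ with a ball is
diffeomorphic to the smooth hypersurface $\{y^q-x^p=s_0(z)\}$ in the
weighted projective space with weights $(1,\dots,1,q,p)$. The ball is a
neighborhood of the point $z=0$. The complement of $\{y=0\}$ in this
hypersurface is the quotient of the Milnor fiber $\{x^p+s_0(z)=1\}$ by a
free action of $\ZZ_p$. It follows that the universal cover of $U$ is a
Liouville filling of the link. It is obtained from the Milnor fiber by a
connected sum with $p$ copies of $\overline\Theta$, followed by $p\nu$
surgeries on $n$-spheres that have transverse dual spheres. Hence it is
$(n-1)$-connected, and its $n$-th Betti number is smaller than the Milnor
number by
\[
 p\,\bigl(2\nu-b_n(\Theta)\bigr)=p\,|c_n[\Theta]|>0 .\qedhere
\]
\end{proof}

\appendix

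\section{Weinstein cobordisms and Donaldson hypersurfaces}

We collect here the two existence results used above.

\begin{theorem}\label{thm:Weinstein}
Let $(E,J)$ be a connected almost complex cobordism of dimension $2m\ge4$
from a non-empty contact manifold to a connected one, with $J$ compatible
with the contact structures. Assume that $E$ is built from its negative
boundary by handles of index at most $m$, and that one component of the
negative boundary is overtwisted. If $m=2$, assume that all boundary
components are overtwisted. Then $J$ is homotopic, relative to the boundary,
to the almost complex structure of a Weinstein cobordism between the given
contact manifolds.
\end{theorem}

For $m\ge3$ this is due to Casals, Murphy and Presas
\cite[Theorem~8.6]{CMP}, see also \cite{EM}. For $m=2$ see the proof of
\cite[Proposition~4.1]{EH}. We recall how it is obtained, in order to
explain the relative statement. The components of the negative boundary are
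joined by $1$-handles. Eliashberg's existence theorem
\cite[Theorem~13.1]{CE} then gives a Weinstein structure with overtwisted
positive boundary, and a homotopy from $J$ that is fixed on the negative
boundary. For $m\ge3$, there is a smoothly trivial Weinstein cobordism from
an overtwisted structure to the prescribed one \cite{CMP}. The overtwisted
structures are identified by the $h$-principle of \cite{El89,BEM}. This
$h$-principle realizes any given homotopy of almost contact structures, so
the total homotopy can be kept fixed on the positive boundary as well.

Let $(D,\omega_D)$ be a closed symplectic manifold of dimension $2d$ with a
compatible almost complex structure, and let $L$ be a Hermitian line bundle
with a connection of curvature $-2\pi i\,\omega_D$. Sections $s_k$ of $L^k$
are \defin{asymptotically holomorphic} if, in the metric rescaled by $k$,
they and their derivatives are bounded, while $\bar\p s_k$ and its
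derivatives are $O(k^{-1/2})$.

\begin{theorem}[Donaldson \cite{Do}, Auroux \cite{Au}]\label{thm:Donaldson}
Let $s_k$ be asymptotically holomorphic, and let $c>0$. For all large $k$
there is a section $s$ of $L^k$ with $|s-s_k|<c$ such that
\begin{itemize}
\item[(i)] $|\bar\p s|<|\p s|$ along $s^{-1}(0)$, so that the zero set is a
symplectic hypersurface which is positively cooriented by $s$;
\item[(ii)] $D$ is obtained from a tubular neighborhood of $s^{-1}(0)$ by
attaching handles of index at least $d$.
\end{itemize}
If $D$ is K\"ahler, then for large $k$ the section $s$ can be joined to a
holomorphic section through sections that satisfy~(i).
\end{theorem}

Property (ii) is the Morse theoretic form of the Lefschetz hyperplane
theorem, proved in these references with the function $\log|s|^2$. The last
statement combines Auroux's asymptotic uniqueness theorem with Donaldson's
construction of uniformly transverse holomorphic sections.

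\end{document}
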